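\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{{\rm i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Strong Szeg\H{o} theorem and Loewner energy for curves in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a logarithmic gas at inverse temperature $\beta=2$ on a rectifiable Jordan curve in $\R^d$, with a uniform neutralizing background. The partition function is shown to stay bounded exactly when the curve is Weil--Petersson in the sense of Bishop, and for such curves we prove a strong Szeg\H{o} formula for all $H^{1/2}$ symbols. The limit is given by a Fredholm determinant that depends only on the chord lengths of the curve. This solves the problem of extending the Loewner energy from the plane to $\R^d$: the resulting functional is M\"obius invariant, equals the Loewner energy on planar curves, and is minimized exactly by circles. It also controls the M\"obius energy, so that in $\R^3$ only finitely many knot types occur below any given level.
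\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Definitions and results}
Let $\Gamma$ be a rectifiable Jordan curve in $\R^d$, $d\ge2$. After a dilation it has length $2\pi$, and we let $\gamma:\T\to\Gamma$ be an arclength parametrization, where $\T=\R/2\pi\Z$. We write $|s-t|$ for the distance in $\T$ and put $\rho(u)=|e^{\I u}-1|$. To $\theta\in\T^n$ we associate the signed measure
\begin{equation*}
\xi=\sum_{\mu=1}^n\delta_{\theta_\mu}-\frac{n}{2\pi}\,dt,
\end{equation*}
and for $g:\T\to\R$ we define
\begin{equation}\label{Zn}
Z_n[g]=\frac1{(2\pi)^nn!}\int_{\T^n}\exp\left(\iint_{s\ne t}\log|\gamma(s)-\gamma(t)|\,d\xi(s)d\xi(t)+\int g\,d\xi\right)d\theta .
\end{equation}
Then $Z_n(\Gamma)=Z_n[0]$ is the \emph{partition function} of $n$ unit charges on $\Gamma$ with logarithmic repulsion, in a uniform background of charge $-n$. The definition requires $\log|\gamma(s)-\gamma(t)|$ to be integrable over $\T^2$, and we set $Z_n(\Gamma)=\infty$ if it is not. When $\Gamma$ is a circle and $g$ has mean zero, \eqref{Zn} is the Toeplitz determinant with symbol $e^g$.

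For a planar curve, Johansson \cite{Jo2} proved that the normalized partition function of the gas without background converges to $\exp(I^L(\Gamma)/24)$. Here $I^L$ is the \emph{Loewner energy} \cite{RW,Wa}. By \cite{TT,Wa} it satisfies
\begin{equation}\label{IL}
I^L(\Gamma)=-12\log\det(I-B^*B),
\end{equation}
where $B$ is the Grunsky operator of the exterior conformal map. Bishop \cite{Bi} proved that $I^L(\Gamma)<\infty$ if and only if $\Gamma$ is a chord-arc curve and $\gamma\in H^{3/2}$, that is,
\begin{equation}\label{WP}
\iint_{\T^2}\frac{|\gamma'(s)-\gamma'(t)|^2}{|s-t|^2}\,dsdt<\infty.
\end{equation}
He showed that this condition has many equivalent forms in every dimension, and used it to define \emph{Weil--Petersson curves} in $\R^d$. We adopt his definition. The chord-arc property of a Jordan curve follows from \eqref{WP}, see Section \ref{sec:trace}.

The class of curves thus extends to $\R^d$, but the energy itself has remained planar. Its known expressions, surveyed in \cite{Wa2}, rest on planar constructions such as Loewner's equation and conformal maps, and a knot has no inside and outside to which these could be applied. The problem we address is to find the extension. It should be given by one formula in all dimensions, be M\"obius invariant, reduce to $I^L$ in the plane, be finite exactly on Weil--Petersson curves, and be minimized exactly by circles. We will see that the gas \eqref{Zn} produces such a functional.

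Let $\cH$ be the Hilbert space of real functions on $\T$, modulo constants, for which
\begin{equation*}
\|f\|^2=\sum_{k\in\Z}|k||f_k|^2<\infty,
\end{equation*}
where $f_k$ are the Fourier coefficients. Its complexification has the orthonormal basis $e_k=e^{\I kt}/\sqrt{|k|}$, $k\neq0$. For an integrable kernel $G(s,t)\sim\sum G_{k\ell}e^{\I ks-\I\ell t}$, let $K[G]$ be the operator whose matrix in this basis is
\begin{equation}\label{KG}
K[G]_{k\ell}=-2\sqrt{|k\ell|}\,G_{k\ell},\qquad k,\ell\ne0 .
\end{equation}
The kernel that matters to us compares the chords of $\Gamma$ with those of the circle:
\begin{equation}\label{A}
A(s,t)=\log\frac{|\gamma(s)-\gamma(t)|}{\rho(s-t)}\quad(s\neq t),\qquad A(s,s)=0,\qquad K=K[A].
\end{equation}
The symmetric operator $K$ takes the place of the Grunsky operator.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a Weil--Petersson curve in $\R^d$. Then $K$ is of trace class, $I+K$ is positive and invertible, and for every $g\in\cH$,
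\begin{equation}\label{szego}
\lim_{n\to\infty}Z_n[g]=\frac1{\sqrt{\det(I+K)}}\exp\left(\frac12\langle(I+K)^{-1}g,g\rangle\right).
\end{equation}
\end{theorem}

The assumption on the curve cannot be weakened.

\begin{theorem}\label{thm:char}
For a rectifiable Jordan curve $\Gamma\subset\R^d$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\Gamma$ is a Weil--Petersson curve;
\item[(ii)] $A$ is integrable and $K$ is of trace class;
\item[(iii)] $\liminf_{n\to\infty}Z_n(\Gamma)<\infty$.
\end{enumerate}
\end{theorem}

By these two theorems the limit
\begin{equation*}
\cL(\Gamma)=24\lim_{n\to\infty}\log Z_n(\Gamma)
\end{equation*}
exists for every rectifiable Jordan curve. It is finite exactly for Weil--Petersson curves, and then
\begin{equation}\label{Ldet}
\cL(\Gamma)=-12\log\det(I+K).
\end{equation}
The next theorem shows that $\cL$ has the remaining properties we asked for. Let $c_k\in\C^d$ be the Fourier coefficients of $\gamma$.

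\begin{theorem}\label{thm:energy}
Let $\Gamma\subset\R^d$ be a rectifiable Jordan curve.
\begin{enumerate}
\item[(a)] If $\Gamma$ lies in a plane, then $\cL(\Gamma)=I^L(\Gamma)$.
\item[(b)] If $M$ is a M\"obius transformation with $\infty\notin M(\Gamma)$, then $\cL(M(\Gamma))=\cL(\Gamma)$.
\item[(c)] We have
\begin{equation}\label{lower}
\cL(\Gamma)\ge4\sum_{k\in\Z}(|k|^3-|k|)|c_k|^2 .
\end{equation}
In particular $\cL(\Gamma)\ge0$, with equality if and only if $\Gamma$ is a circle.
\end{enumerate}
\end{theorem}

The reason for (a) and (b) is a formula that involves no parametrization. For a Weil--Petersson curve we will show that
\begin{equation}\label{intrinsic}
\cL(\Gamma)=-6\log\det(-H^2),\qquad Hf(x)=\frac1\pi\int_\Gamma\log|x-y|\,df(y),
\end{equation}
where $H$ acts on $H^{1/2}$ functions on $\Gamma$ modulo constants. On a circle, $H$ is the Hilbert transform and $-H^2=I$.

\subsection{Discussion}
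The method comes from \cite{Jo2}. There the gas on a planar curve is written as the circular unitary ensemble perturbed by a quadratic form in the traces. The form is linearized by a Gaussian integral, a device also used in \cite{JL}, and the result is estimated by the inequality that accompanies the strong Szeg\H{o} theorem. Our starting point is that this scheme needs only chord lengths.

Three ingredients of \cite{Jo2} are lost in space. The Grunsky inequality is replaced by the positivity of logarithmic energy; a potential theoretic proof of the planar inequality is given in \cite{CJV}. The monotonicity along level curves, which is how rough curves are reached in \cite{Jo2}, is replaced by Lemma \ref{lem:dec}. That lemma depends on using arclength. It makes $K$ trace class, although the Grunsky operator of a planar Weil--Petersson curve is in general only Hilbert--Schmidt. Finally, the lower bounds obtained from orthogonal polynomials are replaced by Jensen's inequality and the chord inequality of L\"uk\H{o} \cite{Lu}, in the Fourier form that was applied to knot energies in \cite{ACFGH}.

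Later work on the planar gas treats general $\beta$ \cite{WZ,CJ}, domains \cite{JV}, arcs \cite{CJV} and external potentials \cite{JW}. The closest precursors of \eqref{Ldet} and \eqref{intrinsic} are also planar. They are Schiffer's Fredholm determinant of the double layer potential \cite{Sc}, and Wang's formula for the energy of a smooth curve as a regularized determinant of the Neumann jump operator \cite{Wa}, which is inverse to the single layer potential. We know of no earlier extension of $I^L$ to $d\ge3$.

\subsection{Knots and the M\"obius energy}
The standard M\"obius invariant functional on space curves is O'Hara's energy \cite{OH,FHW},
\begin{equation*}
E(\Gamma)=\iint_{\T^2}\left(\frac1{|\gamma(s)-\gamma(t)|^2}-\frac1{|s-t|^2}\right)dsdt.
\end{equation*}
Blatt \cite{Bl} proved that it is finite exactly when \eqref{WP} holds. For planar curves $E$ and $I^L$ are compared in \cite{MW}. The following estimate holds in all dimensions.

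\begin{theorem}\label{thm:knot}
There is an absolute constant $C$, independent of $d$, such that every rectifiable Jordan curve $\Gamma\subset\R^d$ satisfies
\begin{equation*}
E(\Gamma)\le C(1+\cL(\Gamma))^2 .
\end{equation*}
\end{theorem}

Freedman, He and Wang \cite{FHW} proved that the chord-arc constant of a curve is bounded in terms of $E$. They also proved that a curve of finite energy in $\R^3$ is a tame knot with crossing number at most $(E-4)/2\pi$. Hence $\cL$ tends to infinity when a curve approaches a self-intersection, and the crossing number is at most $C(1+\cL)^2$. In particular only finitely many knot types occur below any level of $\cL$. We do not know whether the exponent $2$ can be lowered, or whether $\cL$ attains its infimum in each prime knot type, as $E$ does.

\subsection{An example}
Let $\gamma(t)=(ae^{\I t},be^{2\I t})\in\C^2$, with $a,b>0$ and $a^2+4b^2=1$. This curve lies on a three-sphere, so it is M\"obius equivalent to a curve in $\R^3$. Define $x\in(0,1)$ by $x+1/x=2+a^2/b^2$. Up to an additive constant, $A(s,t)=\log|1+xe^{\I(s-t)}|$. Thus $K$ is diagonal with entries $(-x)^{|k|}$, and Euler's product identity gives
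\begin{equation*}
\cL(\Gamma)=-24\sum_{k\ge1}\log\big(1+(-x)^k\big)=24\sum_{k\ge1}\log\big(1+x^{2k-1}\big).
\end{equation*}
As $b\to0$ this is asymptotic to $24b^2$, which is the right side of \eqref{lower}. So the constant $4$ there is sharp. The eigenvalues $(1+(-x)^k)^2$ of $-H^2$ lie on both sides of $1$. In the plane they never exceed $1$, which is why positivity is evident in \eqref{IL} but not in \eqref{intrinsic}.

\section{Proof of the main theorem}\label{sec:main}
Let $\E_n$ denote expectation with respect to the eigenvalue density of a Haar distributed unitary matrix,
\begin{equation*}
\frac1{(2\pi)^nn!}\prod_{\mu\ne\nu}\rho(\theta_\mu-\theta_\nu),
\end{equation*}
and write $W(f)=\int f\,d\xi$. Since $\int_\T\log\rho=0$, the definitions give
\begin{equation}\label{ZE}
Z_n[g]=\E_n\left[\exp\left(\iint A\,d\xi d\xi+W(g)\right)\right].
\end{equation}
We use the following standard facts, see \cite{Me} for the first and \cite{Jo1}, \cite[Ch.~6]{Si} for the second. For every $f\in\cH$,
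\begin{equation}\label{var}
\E_n[W(f)^2]=\sum_k\min(|k|,n)|f_k|^2\le\|f\|^2,
\end{equation}
\begin{equation}\label{sz}
\E_n[e^{W(f)}]\le e^{\|f\|^2/2},\qquad\lim_{n\to\infty}\E_n[e^{W(f)}]=e^{\|f\|^2/2}.
\end{equation}

The analytic input is the next lemma, which is proved in Section \ref{sec:trace}.

\begin{lemma}\label{lem:dec}
Let $\Gamma$ be a Weil--Petersson curve. Then $\gamma$ is bi-Lipschitz, and $A=\sum_{m\ge0}A_m$ pointwise on $\T^2$, with uniformly bounded partial sums. Each $A_m$ is the sum of a uniformly convergent series
\begin{equation*}
A_m(s,t)=\sum_jf_{mj}(s)g_{mj}(t)
\end{equation*}
with continuous real factors, and $\sum_{m,j}\|f_{mj}\|\,\|g_{mj}\|<\infty$.
\end{lemma}

If $G(s,t)=f(s)g(t)$, then \eqref{KG} gives $K[G]=-2f\otimes g$, where $(f\otimes g)h=\langle h,g\rangle f$. The lemma therefore shows that
\begin{equation}\label{Ksum}
K=-2\sum_{m,j}f_{mj}\otimes g_{mj},
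\end{equation}
with convergence in trace norm. So $K$ is of trace class. Let $J$ be the conjugation operator, $Je_k=-\I\sgn(k)e_k$. It is orthogonal on $\cH$, and $J^{-1}=-J$.

\begin{lemma}\label{lem:pos}
If $\Gamma$ is a Weil--Petersson curve, then every eigenvalue of $K$ is larger than $-1$.
\end{lemma}

\begin{proof}
Let $f$ be a real trigonometric polynomial. From \eqref{KG} and the expansion $-\log\rho(u)=\sum_{k\ne0}e^{\I ku}/(2|k|)$ we obtain
\begin{equation*}
\langle(I+K)Jf,Jf\rangle=-\frac1{2\pi^2}\iint\log|\gamma(s)-\gamma(t)|\,f'(s)f'(t)\,dsdt .
\end{equation*}
Insert $-\log r=\frac12\int_0^\infty(e^{-ar^2}-e^{-a})\,da/a$, and write $e^{-a|x|^2}=\int e^{\I y\cdot x}\,dN_a(y)$ with $N_a$ a nondegenerate Gaussian measure on $\R^d$. Since $\int f'=0$, this gives
\begin{equation}\label{posform}
\langle(I+K)Jf,Jf\rangle=\frac1{4\pi^2}\int_0^\infty\!\!\int_{\R^d}|\Phi_f(y)|^2\,dN_a(y)\frac{da}a,\qquad
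\Phi_f(y)=\int_\T f(t)\,\frac{d}{dt}e^{\I y\cdot\gamma(t)}\,dt .
\end{equation}
Hence $I+K\ge0$.

Suppose that $(I+K)Jf=0$ for some $f\in\cH$. Apply \eqref{posform} to the partial sums of the Fourier series of $f$. They converge in $\cH$ and in $L^2$, so Fatou's lemma shows that the continuous function $\Phi_f$ vanishes identically. By Fourier inversion, $\int f\,(F\circ\gamma)'=0$ for all $F\in C_c^\infty(\R^d)$.

Now let $u$ be a smooth function on $\T$. Since $\gamma$ is bi-Lipschitz, $u=F\circ\gamma$ for a compactly supported Lipschitz function $F$ on $\R^d$. If $F_\epsilon$ are mollifications of $F$, then $F_\epsilon\circ\gamma\to u$ uniformly with bounded derivatives. Thus $(F_\epsilon\circ\gamma)'\to u'$ weakly in $L^2$, and $\int fu'=0$. So $f$ is constant, that is, $f=0$ in $\cH$.
\end{proof}

As $K$ is compact, it follows that $I+K$ is invertible. Let $(\varphi_j)$ be an orthonormal basis of $\cH$ with $K\varphi_j=\lambda_j\varphi_j$, and put $W_j=W(\varphi_j)$. We claim that, almost surely,
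\begin{equation}\label{quad}
\iint A\,d\xi d\xi=-\frac12\sum_j\lambda_jW_j^2 .
\end{equation}
By \eqref{var} we have $\E_n|W(f)W(g)|\le\|f\|\,\|g\|$. The assignment $f\otimes g\mapsto W(f)W(g)$ therefore extends to a bounded linear map $Q$ from the trace class to the space of integrable random variables. By uniform convergence, $\iint A_m\,d\xi d\xi=\sum_jW(f_{mj})W(g_{mj})$. Summing over $m$, with bounded convergence on the left and \eqref{Ksum} on the right, we get $\iint A\,d\xi d\xi=-\frac12Q(K)$. Since $K=\sum\lambda_j\varphi_j\otimes\varphi_j$ in trace norm, \eqref{quad} follows.

By \eqref{ZE} and \eqref{quad},
\begin{equation*}
Z_n[g]=\E_n[e^{X}],\qquad X=-\frac12\sum_j\lambda_jW_j^2+W(g).
\end{equation*}
The limit in \eqref{sz} shows that any finite collection of the variables $W(f)$ converges in law to a centered Gaussian vector with covariances $\langle f,\tilde f\rangle$. Moreover $\E_n|\sum_{j>m}\lambda_jW_j^2|\le\sum_{j>m}|\lambda_j|$ for all $n$. Hence $X$ converges in law to
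\begin{equation*}
X_\infty=\sum_j\Big(-\frac12\lambda_ju_j^2+\langle g,\varphi_j\rangle u_j\Big),
\end{equation*}
where the $u_j$ are independent standard Gaussians.

It remains to prove uniform integrability. By Lemma \ref{lem:pos} we can choose $p>1$ and $\kappa<1$ such that $\mu_j:=p\max(-\lambda_j,0)\le\kappa$ for all $j$. Put $h=pg$, and let $\E_u$ denote expectation over the $u_j$. Linearizing the squares by a Gaussian integral and using the inequality in \eqref{sz}, we find
\begin{align*}
\E_n\exp\bigg(\frac12\sum_{j\le m}\mu_jW_j^2+W(h)\bigg)
&=\E_u\E_n\exp W\bigg(h+\sum_{j\le m}\sqrt{\mu_j}\,u_j\varphi_j\bigg)\\
&\le\E_u\exp\bigg(\frac12\Big\|h+\sum_{j\le m}\sqrt{\mu_j}\,u_j\varphi_j\Big\|^2\bigg)\\
&\le\exp\left(\frac{\|h\|^2}{2(1-\kappa)}\right)\prod_{j}(1-\mu_j)^{-1/2}.
\end{align*}
The product converges because $\sum\mu_j<\infty$. Letting $m\to\infty$ by monotone convergence, we get $\sup_n\E_n[e^{pX}]<\infty$. Consequently $Z_n[g]\to\E_u[e^{X_\infty}]$.

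The same bound holds with the $u_j$ in place of the $W_j$, so the last expectation can be computed one coordinate at a time. It equals
\begin{equation*}
\prod_j(1+\lambda_j)^{-1/2}\exp\left(\frac{\langle g,\varphi_j\rangle^2}{2(1+\lambda_j)}\right),
\end{equation*}
which is the right side of \eqref{szego}. This proves Theorem \ref{thm:main}, given Lemma \ref{lem:dec}.

\section{Proof of Lemma \ref{lem:dec}}\label{sec:trace}
Put $\tau=\gamma'$, so that $|\tau|=1$ almost everywhere. If $I$ is an arc of $\T$ of length $u\le\pi$ with endpoints $s$ and $t$, then
\begin{equation*}
|\gamma(s)-\gamma(t)|^2=u^2-\frac12\iint_{I^2}|\tau(x)-\tau(y)|^2\,dxdy\ge u^2\left(1-\frac12\iint_{I^2}\frac{|\tau(x)-\tau(y)|^2}{|x-y|^2}\,dxdy\right).
\end{equation*}
By \eqref{WP} the last integral tends to zero with $u$, uniformly in $I$. Together with injectivity and compactness, this shows that $\gamma$ is bi-Lipschitz, as in \cite{Bl}. In particular $A$ is bounded.

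We decompose the complement of the diagonal into Whitney pieces. Fix a smooth even function $\Psi$, nonincreasing in $|u|$, which equals $1$ for $|u|\le1/20$ and $0$ for $|u|\ge1/10$. For each $\ell=1,1/2,1/4,\dots$ take a smooth partition of unity on $\T$ consisting of $O(1/\ell)$ functions, with $j$th derivatives $O(\ell^{-j})$, supported in evenly spaced arcs of length $\ell/10$. Multiply these functions of $t$ by
\begin{equation*}
\Psi((s-t)/\ell)-\Psi(2(s-t)/\ell),
\end{equation*}
and enumerate the products, over all $\ell$, as $\chi_m(s,t)$, $m\ge1$. With $\chi_0=1-\Psi(s-t)$, the $\chi_m$ are nonnegative, vanish on the diagonal, and sum to $1$ off it. We set $A_m=\chi_mA$. Then $A=\sum A_m$ with uniformly bounded partial sums.

For $m\ge1$, let $\ell_m$ be the scale of $\chi_m$. There is an arc $I_m$ of length $\ell_m$ such that, on the support of $\chi_m$, both $s$ and $t$ lie in the middle half of $I_m$ and $|s-t|\ge\ell_m/40$. The arcs of a given scale can be taken to have bounded overlap. Define
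\begin{equation*}
\omega_m=\min_{e\in\R^d,\,|e|=1}\left(\frac1{\ell_m}\int_{I_m}|\tau-e|^4\right)^{1/2}.
\end{equation*}

\begin{lemma}\label{lem:osc}
We have $\sum_{m\ge1}(\omega_m+\ell_m^2)<\infty$.
\end{lemma}

\begin{proof}
This is a mean oscillation estimate of the kind found in \cite{Do}. Let $\bar\tau$ be the mean of $\tau$ over $I_m$, and let $e$ be a unit vector closest to $\bar\tau$. Then $|\bar\tau-e|\le|\bar\tau-\tau(x)|$ for almost every $x$, so $|\tau-e|\le2|\tau-\bar\tau|$. The Sobolev embedding $H^{1/4}\subset L^4$ on the unit interval gives, after scaling,
\begin{equation*}
\omega_m\le C\ell_m^{-1/2}\iint_{I_m^2}\frac{|\tau(x)-\tau(y)|^2}{|x-y|^{3/2}}\,dxdy .
\end{equation*}
A pair $(x,y)$ lies in boundedly many squares $I_m^2$ of each scale, and only if $\ell_m\ge|x-y|$. The sum of $\ell_m^{-1/2}$ over these squares is at most $C|x-y|^{-1/2}$. Hence $\sum\omega_m<\infty$ by \eqref{WP}. Since there are $O(1/\ell)$ pieces of scale $\ell$, also $\sum\ell_m^2<\infty$.
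\end{proof}

Let $\cA$ be the Banach space of functions on $[0,1]^2$ of the form $\sum_jf_j(s)g_j(t)$, normed by the infimum of $\sum_j\|f_j\|_{H^1}\|g_j\|_{H^1}$ over all representations. Such series converge uniformly. Since $H^1[0,1]$ is an algebra, we have $\|G_1G_2\|_\cA\le C\|G_1\|_\cA\|G_2\|_\cA$. A Fourier expansion shows that smooth functions belong to $\cA$, with norm controlled by finitely many derivatives. We define $\cA(\T^2)$ in the same way.

Fix $m\ge1$. Rescale $I_m$ to $[0,1]$, and dilate the curve by $1/\ell_m$ so that it still has unit speed. With $e$ the minimizer in the definition of $\omega_m$, write
\begin{equation*}
\gamma(s)=\gamma(0)+se+\eta(s),\qquad b(s)=e\cdot\eta(s).
\end{equation*}
Since $\tau$ and $e$ are both unit vectors,
\begin{equation}\label{key}
b'=e\cdot(\tau-e)=-\tfrac12|\tau-e|^2 .
\end{equation}
This is the point where arclength is essential: the tangential deviation $b$ is quadratic in the oscillation of $\tau$. From \eqref{key} and $\eta(0)=0$ we get
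\begin{equation*}
\|b\|_{H^1}\le C\omega_m,\qquad\|\eta\|_{H^1}^2\le C\omega_m .
\end{equation*}
Fix a smooth function $q$ with $q(u)=1/u$ for $|u|\ge1/40$, and put
\begin{equation*}
V(s,t)=2q(s-t)\big(b(s)-b(t)\big)+q(s-t)^2|\eta(s)-\eta(t)|^2 .
\end{equation*}
Then $\|V\|_\cA\le C\omega_m$, and on the support of $\chi_m$ we have $|\gamma(s)-\gamma(t)|^2=(s-t)^2(1+V)$. So in the rescaled variables
\begin{equation*}
A_m=\frac12\chi_m\log(1+V)+\chi_m\log\frac{\ell_m|s-t|}{\rho(\ell_m(s-t))} .
\end{equation*}
The rescaled $\chi_m$ are bounded in $\cA$. The last logarithm is smooth, and each of its derivatives is $O(\ell_m^2)$. By Lemma \ref{lem:osc}, for all but finitely many $m$ the number $\omega_m$ is so small that the power series of $\log(1+V)$ converges in $\cA$, with sum of norm at most $C\omega_m$. For these $m$,
\begin{equation*}
\|A_m\|_\cA\le C(\omega_m+\ell_m^2).
\end{equation*}

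Choose a representation of $A_m$ that attains its norm up to a factor $2$. Multiply all the factors by a fixed smooth cutoff, which equals $1$ on $[1/4,3/4]$ and vanishes near $0$ and $1$. This does not change $A_m$, and the factors can now be scaled back and extended by zero to $\T$. We have $\|f\|^2\le C\|f\|_{L^2}\|f'\|_{L^2}$, and the right side is invariant under this scaling. Thus
\begin{equation*}
\sum_j\|f_{mj}\|\,\|g_{mj}\|\le C(\omega_m+\ell_m^2),
\end{equation*}
which is summable in $m$.

Finitely many pieces remain, among them $A_0$. On the support of each of them, $|\gamma(s)-\gamma(t)|$ is bounded below. There we can write
\begin{equation*}
\log|\gamma(s)-\gamma(t)|=F(\gamma(s)-\gamma(t))=\int_{\R^d}\hat F(y)\,e^{\I y\cdot\gamma(s)}e^{-\I y\cdot\gamma(t)}\,dy
\end{equation*}
for some real $F\in C_c^\infty(\R^d)$. Since $\|e^{\I y\cdot\gamma}\|_{H^1}\le C(1+|y|)$, the real part of this integral converges in $\cA(\T^2)$. The functions $\chi_m$ and $\chi_m\log\rho(s-t)$ are smooth. Hence $A_m\in\cA(\T^2)$, which gives the required representation for these pieces as well. The lemma is proved.

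\section{Proofs of Theorems \ref{thm:char} and \ref{thm:energy}}\label{sec:energy}
If $A$ is not integrable, then (ii) and (iii) of Theorem \ref{thm:char} fail by definition, and (i) fails by Lemma \ref{lem:dec}. In that case \eqref{lower} is trivial. In the next two lemmas we therefore assume that $A$ is integrable. Put
\begin{equation*}
a(u)=\frac1{2\pi}\int_\T A(t+u,t)\,dt\sim\sum_kA_{kk}e^{\I ku},\qquad
\cT=-\frac2\pi\int_{-\pi}^\pi\frac{a(u)}{\rho(u)^2}\,du,\qquad
M_n=\E_n\iint A\,d\xi d\xi .
\end{equation*}

\begin{lemma}\label{lem:T}
We have $a\le0$, and
\begin{equation}\label{Tlow}
\cT\ge\frac13\sum_k(|k|^3-|k|)|c_k|^2 .
\end{equation}
Furthermore $\log Z_n(\Gamma)\ge M_n\ge0$, and $M_n\to\cT/2$ in $[0,\infty]$.
\end{lemma}

\begin{proof}
The mean of $|\gamma(t+u)-\gamma(t)|^2$ over $t$ is $\sum|c_k|^2\rho(ku)^2$, and $\sum k^2|c_k|^2=1$. Jensen's inequality and $\log x\le x-1$ give
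\begin{equation*}
-2a(u)\ge\sum_k|c_k|^2\left(k^2-\frac{\rho(ku)^2}{\rho(u)^2}\right)=\sum_k|c_k|^2\sum_{|j|<|k|}(|k|-|j|)(1-\cos ju)\ge0 .
\end{equation*}
Now use $\int_{-\pi}^\pi(1-\cos ju)\rho(u)^{-2}du=\pi|j|$ and $\sum_{|j|<|k|}(|k|-|j|)|j|=(|k|^3-|k|)/3$ to obtain \eqref{Tlow}.

The inequality $\log Z_n(\Gamma)\ge M_n$ is Jensen's inequality applied to \eqref{ZE}. The two-point correlation function of the eigenvalues is $(2\pi)^{-2}(n^2-\rho(nu)^2/\rho(u)^2)$, where $u=s-t$, see \cite{Me}. Since $A$ vanishes on the diagonal,
\begin{equation}\label{Mn}
M_n=-\frac1{2\pi}\int_{-\pi}^\pi a(u)\frac{\rho(nu)^2}{\rho(u)^2}\,du=-\frac1\pi\int_{-\pi}^\pi\frac{a(u)}{\rho(u)^2}(1-\cos nu)\,du\ge0 .
\end{equation}
If $\cT<\infty$, then $M_n\to\cT/2$ by the Riemann--Lebesgue lemma. If $\cT=\infty$, we restrict the integral to $|u|>\delta$, let $n\to\infty$ and then $\delta\to0$, and find that $M_n\to\infty$.
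\end{proof}

\begin{lemma}\label{lem:tr}
If $K$ is of trace class, then $\cT=-\tr K$.
\end{lemma}

\begin{proof}
Let $\varphi_j$ be orthonormal eigenfunctions of $K$, represented by functions of mean zero. They are then bounded in $L^2$. Comparing Fourier coefficients, we see that for some $v\in L^1(\T)$,
\begin{equation*}
A(t+u,t)=R_u(t):=v(t+u)+v(t)-\frac12\sum_j\lambda_j\varphi_j(t+u)\varphi_j(t)
\end{equation*}
for almost every $(u,t)$. The map $u\mapsto R_u$ is continuous into $L^1(\T)$. On the other hand, $A(t+u,t)\to0$ as $u\to0$ at every $t$ where $\gamma$ has a unit derivative. Hence $R_0=0$.

So $a$ agrees almost everywhere with a continuous function that vanishes at $0$. Its Fourier series converges absolutely, since $2\sum|k||A_{kk}|=\sum|K_{kk}|<\infty$. It follows that $\sum_kA_{kk}=0$. Expanding the Fej\'er kernel in \eqref{Mn}, we get
\begin{equation*}
M_n=-\sum_{|k|<n}(n-|k|)A_{kk}=\sum_k\min(|k|,n)A_{kk}\longrightarrow-\frac12\tr K .
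\end{equation*}
The claim now follows from Lemma \ref{lem:T}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Theorem \ref{thm:main} shows that (i) implies (ii) and (iii). Each of (ii) and (iii) implies $\cT<\infty$, by Lemma \ref{lem:tr} and Lemma \ref{lem:T} respectively. Then $\sum|k|^3|c_k|^2<\infty$ by \eqref{Tlow}, and this is equivalent to \eqref{WP}.
\end{proof}

For a Weil--Petersson curve, \eqref{Ldet} and Lemma \ref{lem:tr} split the energy into two nonnegative parts:
\begin{equation}\label{split}
\cL(\Gamma)=12\,\cT+12\sum_j\big(\lambda_j-\log(1+\lambda_j)\big).
\end{equation}

We turn to invariance. For a bi-H\"older embedding $\eta:\T\to\R^d$, define $A_\eta$ and $K_\eta$ by \eqref{A} with $\eta$ in place of $\gamma$, and put
\begin{equation*}
H_\eta f(s)=\frac1\pi\int_\T\log|\eta(s)-\eta(t)|\,f'(t)\,dt .
\end{equation*}
The kernel belongs to $L^q(dt)$ for every $q<\infty$, uniformly in $s$. So $H_\eta$ is continuous from $W^{1,p}$ to $L^\infty$ for every $p>1$. Applying it to $e_\ell$ and using \eqref{KG}, we find that
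\begin{equation}\label{HK}
H_\eta=(I+K_\eta)J
\end{equation}
on trigonometric polynomials, modulo constants. Suppose that $K_\eta$ is bounded on $\cH$. Since $W^{1,p}$ embeds continuously in $\cH$, \eqref{HK} then holds on $W^{1,p}$, and we use it to extend $H_\eta$ to $\cH$. We have
\begin{equation}\label{H2}
-H_\eta^2=(I+K_\eta)\,J(I+K_\eta)J^{-1}.
\end{equation}
Thus $\det(-H_\eta^2)=\det(I+K_\eta)^2$ whenever $K_\eta$ is of trace class. For $\eta=\gamma$ this proves \eqref{intrinsic}.

\begin{lemma}\label{lem:sim}
Let $\Gamma$ be a Weil--Petersson curve and $M$ a M\"obius transformation with $\infty\notin M(\Gamma)$. Let $h$ be an orientation preserving, quasisymmetric and absolutely continuous homeomorphism of $\T$, with $h'\in L^p$ for some $p>1$. Put $\eta=M\circ\gamma\circ h$. If $K_\eta$ is bounded, then $H_\eta$ is similar to $H_\gamma$.
\end{lemma}

\begin{proof}
A quasisymmetric homeomorphism is bi-H\"older, so $\eta$ is bi-H\"older. The composition operator $Uf=f\circ h$ is bounded and invertible on $\cH$, see \cite{NS}. If $|M'|$ denotes the conformal factor of $M$, then
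\begin{equation*}
\log|Mx-My|=\log|x-y|+\tfrac12\log|M'(x)|+\tfrac12\log|M'(y)| .
\end{equation*}
Let $f$ be smooth, so that $f\circ h\in W^{1,p}$. In the integral defining $H_\eta(f\circ h)$, the second term on the right contributes zero and the third contributes a constant. A change of variables in the first term gives $H_\eta Uf=UH_\gamma f$ modulo constants. By density, $H_\eta U=UH_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
We begin with (b). Let $\Gamma$ be a Weil--Petersson curve. After composing $M$ with a dilation we may assume that $M(\Gamma)$ has length $2\pi$. Its arclength parametrization is $\eta=M\circ\gamma\circ h$ with $h$ bi-Lipschitz. We have $\eta'=(O\gamma')\circ h$, where $O=(DM/|M'|)\circ\gamma$ is a Lipschitz matrix function. Multiplication by Lipschitz functions and bi-Lipschitz changes of variable preserve $H^{1/2}$, so $M(\Gamma)$ is a Weil--Petersson curve. In particular $K_\eta$ is of trace class. Lemma \ref{lem:sim} and \eqref{intrinsic} give $\cL(M(\Gamma))=\cL(\Gamma)$. If $\Gamma$ is not a Weil--Petersson curve, the same argument applied to $M^{-1}$ shows that both energies are infinite.

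Next we prove (a). By Bishop's theorem and Theorem \ref{thm:char}, $\cL$ and $I^L$ are finite on the same planar curves. So assume that $\Gamma\subset\C$ is a Weil--Petersson curve, positively oriented. Let $\phi$ be the exterior conformal map, with Grunsky expansion
\begin{equation}\label{grunsky}
\log\frac{\phi(z)-\phi(w)}{z-w}=\log\phi'(\infty)-\sum_{k,\ell\ge1}a_{k\ell}z^{-k}w^{-\ell},\qquad B=\big(\sqrt{k\ell}\,a_{k\ell}\big)_{k,\ell\ge1}.
\end{equation}
Write $\eta(t)=\phi(e^{\I t})=\gamma(h(t))$. Since $\Gamma$ is chord-arc, Lavrentiev's theorem states that $h$ is absolutely continuous and that $h'$ is an $A_\infty$ weight, see \cite[Ch.~VII]{GM}. Hence $h$ satisfies the assumptions of Lemma \ref{lem:sim}.

The map $\phi$ has a quasiconformal extension to the plane, so it is bi-H\"older on bounded sets. We may therefore let $|z|=|w|\to1$ in the real part of \eqref{grunsky}, by dominated convergence, and read off the Fourier coefficients of $A_\eta$. For $k,\ell\ge1$ this gives
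\begin{equation*}
(K_\eta)_{-k,\ell}=B_{k\ell},\qquad(K_\eta)_{k,-\ell}=\overline{B_{k\ell}},\qquad(K_\eta)_{k,\ell}=(K_\eta)_{-k,-\ell}=0 .
\end{equation*}
So $K_\eta$ is bounded, by the Grunsky inequality, and it anticommutes with $J$. Then \eqref{H2} becomes
\begin{equation*}
-H_\eta^2=I-K_\eta^2=(I-B^*B)\oplus(I-BB^*).
\end{equation*}
By Lemma \ref{lem:sim} this operator is similar to $-H_\gamma^2$. Taking determinants, we get $\det(I-B^*B)^2=\det(I+K)^2$. Both determinants are nonnegative, so (a) follows from \eqref{IL} and \eqref{Ldet}.

Finally, Lemma \ref{lem:T} gives $\cL(\Gamma)\ge12\,\cT$ and hence \eqref{lower}. If $\cL(\Gamma)=0$, then $c_k=0$ for $|k|\ge2$. Thus $\gamma(t)=c_0+v\cos t+w\sin t$, and unit speed forces $v$ and $w$ to be orthonormal. Conversely, $A=0$ for a circle. This proves (c).
\end{proof}

\section{Proof of Theorem \ref{thm:knot}}
We may assume that $\Gamma$ is a Weil--Petersson curve, and we write $\Lambda=1+\cL(\Gamma)$. In this section $C$ and $c$ denote positive absolute constants. Define the distortion
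\begin{equation*}
D(s,t)=\frac{|s-t|}{|\gamma(s)-\gamma(t)|}\ge1,
\end{equation*}
and the double difference
\begin{equation*}
\Delta(s,s',t,t')=A(s,t)+A(s',t')-A(s',t)-A(s,t').
\end{equation*}
Thus $\Delta$ is the logarithm of a cross-ratio on $\Gamma$, divided by the corresponding cross-ratio on the circle.

\begin{lemma}\label{lem:three}
We have
\begin{gather}
\iint_{\T^2}\frac{\log D(s,t)}{|s-t|^2}\,dsdt\le C\Lambda,\label{F1}\\
\int_{\T^4}\frac{\Delta(s,s',t,t')^2}{\rho(s-s')^2\rho(t-t')^2}\,dsds'dtdt'\le C\Lambda^2,\label{F2}\\
\big|\{t:|\gamma(t)-x|\le r\}\big|\le C\Lambda r\qquad(x\in\R^d,\ r>0).\label{F3}
\end{gather}
\end{lemma}

\begin{proof}
With $u=s-t$ we have $\log D=-A+\log(|u|/\rho(u))$, and the last term is $O(u^2)$. Since $\log D\ge0$ and $\rho(u)\le|u|$, the left side of \eqref{F1} is at most $\pi^2\cT+C$. So \eqref{F1} follows from \eqref{split}.

For $\lambda>-1$ we have $\lambda-\log(1+\lambda)\ge c\min(\lambda^2,|\lambda|)$. Hence \eqref{split} gives
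\begin{equation*}
\sum_j\lambda_j^2\le\sum_{|\lambda_j|\le1}\lambda_j^2+\Big(\sum_{\lambda_j>1}\lambda_j\Big)^2\le C\Lambda^2 .
\end{equation*}
Apply the identity $\iint|f(s)-f(s')|^2\rho(s-s')^{-2}dsds'=4\pi^2\|f\|^2$ in each variable of $A$. It shows that the left side of \eqref{F2} equals $16\pi^4\sum|k\ell||A_{k\ell}|^2=4\pi^4\sum\lambda_j^2$. This proves \eqref{F2}.

Let $\delta$ be the diameter of $\Gamma$. If $6\delta\le\pi$, then $\log D\ge1$ for $3\delta\le|s-t|\le6\delta$, and \eqref{F1} gives $1/\delta\le C\Lambda$. This bound is trivial if $6\delta>\pi$. By scaling, every Weil--Petersson curve, in any dimension, has length at most $C\Lambda$ times its diameter.

We apply this to the image of $\Gamma$ under $y\mapsto(y-x)/r$ followed by inverse stereographic projection onto the unit sphere of $\R^{d+1}$. The composed map is the restriction of a M\"obius transformation of $\R^{d+1}$, so it preserves $\Lambda$ by Theorem \ref{thm:energy}(b). The image has diameter at most $2$, and the conformal factor is at least $1/r$ on the ball $|y-x|\le r$. This gives \eqref{F3}.
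\end{proof}

The integrand of $E(\Gamma)$ is $(D^2-1)/|s-t|^2$. On the set where $D\le10^4$ we have $D^2-1\le C\log D$, so this set contributes at most $C\Lambda$ by \eqref{F1}. It remains to prove that
\begin{equation}\label{far}
\iint_{D>10^4}\frac{dsdt}{|\gamma(s)-\gamma(t)|^2}\le C\Lambda^2 .
\end{equation}
To a pair $(s,t)$ in this region we assign the number $r\in2^{\Z}$ with $r/2<|\gamma(s)-\gamma(t)|\le r$. Then $|s-t|>5000r$, and in particular $100r<\pi$. For such $r$ define
\begin{equation*}
S(s,r)=\{s':|s'-s|\le100r,\ |\gamma(s')-\gamma(s)|\ge20r\},\qquad
\mathcal B_r=\{s:|S(s,r)|<50r\}.
\end{equation*}
So $\mathcal B_r$ consists of the points near which the curve is crumpled at scale $r$.

Consider first the pairs for which $s$ or $t$ lies in $\mathcal B_r$. Let $s\in\mathcal B_r$. The set $50r<|s'-s|\le100r$ has measure $100r$, and on a subset of measure at least $50r$ we have $D(s,s')\ge5/2$. The integral of $|s-s'|^{-2}\log D(s,s')$ over this set is thus at least $c/r$. The sets belonging to different $r$ are disjoint, so \eqref{F1} yields
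\begin{equation*}
\sum_r\frac{|\mathcal B_r|}r\le C\Lambda .
\end{equation*}
By \eqref{F3}, these pairs contribute at most $2\sum_r4r^{-2}|\mathcal B_r|\,C\Lambda r\le C\Lambda^2$ to \eqref{far}.

Now suppose that neither $s$ nor $t$ lies in $\mathcal B_r$, and take $s'\in S(s,r)$ and $t'\in S(t,r)$. Put $\alpha=|\gamma(s)-\gamma(s')|$ and $\alpha'=|\gamma(t)-\gamma(t')|$, both of which are at least $20r$. By the triangle inequality,
\begin{equation*}
\frac{|\gamma(s)-\gamma(t)|\,|\gamma(s')-\gamma(t')|}{|\gamma(s')-\gamma(t)|\,|\gamma(s)-\gamma(t')|}\le\frac{r(\alpha+\alpha'+r)}{(\alpha-r)(\alpha'-r)}\le\frac{41}{361}<\frac18 .
\end{equation*}
On the other hand, $\rho(s-t)\ge\frac2\pi|s-t|>3000r$, and $\rho$ is $1$-Lipschitz. Therefore
\begin{equation*}
\frac{\rho(s-t)\rho(s'-t')}{\rho(s'-t)\rho(s-t')}\ge\frac{14}{15}\Big(\frac{30}{31}\Big)^2>\frac12 .
\end{equation*}
It follows that $|\Delta(s,s',t,t')|\ge\log4>1$. Integrating over $S(s,r)\times S(t,r)$, we obtain
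\begin{equation*}
\iint_{\T^2}\frac{\Delta(s,s',t,t')^2}{\rho(s-s')^2\rho(t-t')^2}\,ds'dt'\ge\frac{(50r)^2}{(100r)^4}\ge\frac{c}{|\gamma(s)-\gamma(t)|^2}.
\end{equation*}
By \eqref{F2}, these pairs also contribute at most $C\Lambda^2$. This establishes \eqref{far} and completes the proof of Theorem \ref{thm:knot}.

\begin{thebibliography}{99}

\bibitem{ACFGH} Abrams, A., Cantarella, J., Fu, J. H. G., Ghomi, M., Howard, R., \emph{Circles minimize most knot energies}, Topology {\bf 42} (2003), 381--394.

\bibitem{Bi} Bishop, C. J., \emph{Weil--Petersson curves, $\beta$-numbers, and minimal surfaces}, Ann. of Math. (2) {\bf 202} (2025).

\bibitem{Bl} Blatt, S., \emph{Boundedness and regularizing effects of O'Hara's knot energies}, J. Knot Theory Ramifications {\bf 21} (2012), 1250010.

\bibitem{CJ} Courteaut, K., Johansson, K., \emph{Partition function for the 2d Coulomb gas on a Jordan curve}, arXiv:2304.09726.

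\bibitem{CJV} Courteaut, K., Johansson, K., Viklund, F., \emph{Planar Coulomb gas on a Jordan arc at any temperature}, arXiv:2504.19887.

\bibitem{Do} Dorronsoro, J. R., \emph{Mean oscillation and Besov spaces}, Canad. Math. Bull. {\bf 28} (1985), 474--480.

\bibitem{FHW} Freedman, M. H., He, Z.-X., Wang, Z., \emph{M\"obius energy of knots and unknots}, Ann. of Math. (2) {\bf 139} (1994), 1--50.

\bibitem{GM} Garnett, J. B., Marshall, D. E., \emph{Harmonic measure}, Cambridge University Press, Cambridge, 2005.

\bibitem{Jo1} Johansson, K., \emph{On Szeg\H{o}'s asymptotic formula for Toeplitz determinants and generalizations}, Bull. Sci. Math. (2) {\bf 112} (1988), 257--304.

\bibitem{Jo2} Johansson, K., \emph{Strong Szeg\H{o} theorem on a Jordan curve}, in: Toeplitz Operators and Random Matrices, In Memory of Harold Widom, Birkh\"auser, 2022.

\bibitem{JL} Johansson, K., Lambert, G., \emph{Multivariate normal approximation for traces of random unitary matrices}, arXiv:2002.01879.

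\bibitem{JV} Johansson, K., Viklund, F., \emph{Coulomb gas and the Grunsky operator on a Jordan domain with corners}, arXiv:2309.00308.

\bibitem{JW} Johansson, K., Wolfs, T., \emph{Limit theorems for Coulomb gases on a Jordan curve in an external potential}, arXiv:2609.20675.

\bibitem{Lu} L\"uk\H{o}, G., \emph{On the mean length of the chords of a closed curve}, Israel J. Math. {\bf 4} (1966), 23--32.

\bibitem{MW} Martino, D., Wang, Y., \emph{Comparing the M\"obius and the Loewner energy of a Jordan curve}, arXiv:2611.41436.

\bibitem{Me} Meckes, E. S., \emph{The random matrix theory of the classical compact groups}, Cambridge University Press, Cambridge, 2019.

\bibitem{NS} Nag, S., Sullivan, D., \emph{Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}, Osaka J. Math. {\bf 32} (1995), 1--34.

\bibitem{OH} O'Hara, J., \emph{Energy of a knot}, Topology {\bf 30} (1991), 241--247.

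\bibitem{RW} Rohde, S., Wang, Y., \emph{The Loewner energy of loops and regularity of driving functions}, Int. Math. Res. Not. IMRN 2021, no. 10.

\bibitem{Sc} Schiffer, M., \emph{The Fredholm eigen values of plane domains}, Pacific J. Math. {\bf 7} (1957), 1187--1225.

\bibitem{Si} Simon, B., \emph{Orthogonal polynomials on the unit circle, Part 1}, American Mathematical Society, Providence, 2005.

\bibitem{TT} Takhtajan, L. A., Teo, L.-P., \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. {\bf 183} (2006), no. 861.

\bibitem{Wa} Wang, Y., \emph{Equivalent descriptions of the Loewner energy}, Invent. Math. {\bf 218} (2019), 573--621.

\bibitem{Wa2} Wang, Y., \emph{Behind the equivalent descriptions of the Loewner energy}, arXiv:2611.24774.

\bibitem{WZ} Wiegmann, P., Zabrodin, A., \emph{Dyson gas on a curved contour}, J. Phys. A {\bf 55} (2022), 165202.

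\end{thebibliography}
\end{document}
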